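# Arnold diffusion in the planar three-body problem for arbitrary masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global instability in the planar three-body problem for any three positive masses, on every level of negative energy and sufficiently large angular momentum. The third body always stays far away. Nevertheless the eccentricity of the inner binary can follow any itinerary in $[0,1]$, with any prescribed accuracy, and a nearly circular binary can be driven to collision. For the restricted elliptic problem we prove that, for all masses and all eccentricities of the primaries, the angular momentum of the comet can follow any itinerary in a half-line. In particular it can tend to infinity.

## 1. Results

Consider three bodies in the plane. Let $\zeta(t)$ be the eccentricity of the osculating ellipse of the pair $(m_0,m_1)$, the *binary*. Let $E$ be the total energy and $\mathcal C$ the total angular momentum.

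**Theorem A.** *Let $m_0,m_1,m_2>0$, $E<0$ and $\delta>0$. For every sufficiently large $|\mathcal C|$ the following holds on the level $(E,\mathcal C)$.*

1. *For every sequence $\zeta_1,\zeta_2,\ldots\in[0,1]$ there are a collision-free solution on $[0,\infty)$ and times $t_i\uparrow\infty$ with $|\zeta(t_i)-\zeta_i|<\delta$. The binary can be chosen prograde or retrograde. The solution is oscillatory: its diameter has finite $\liminf$ and infinite $\limsup$.*
2. *There is a solution with $\zeta(0)<\delta$ that ends in a collision of $m_0$ and $m_1$.*

*Along these solutions the semimajor axis of the binary is constant up to a factor $1+O(\mathcal C^{-6})$, and the third body stays at distance at least $c\,\mathcal C^2$.*

**Theorem B.** *Consider the restricted planar elliptic problem with any masses $m_0,m_1>0$ and any eccentricity $\zeta\in(0,1)$. Let $q$ and $G$ be the position and angular momentum of the comet. There is $G_*$ with the following property. For every sequence $G_i\ge G_*$ there are a solution on $[0,\infty)$ and times $t_i\uparrow\infty$ such that $G(t_i)=G_i$ and $\limsup|q|=\infty$. On $[t_i,t_{i+1}]$, $G$ stays within distance $1$ of the interval with endpoints $G_i,G_{i+1}$.*

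*In particular, there are solutions with $G(t)\to\infty$, and there are oscillatory solutions.*

We give no estimate of the diffusion time.

### Previous results

Arnold [A] conjectured that his mechanism of instability applies to the three-body problem.

*The restricted problem.* Delshams, Kaloshin, de la Rosa and Seara [DKRS] obtained drift in the range $C\le G\le c/\zeta$, for small $\zeta$ and a mass ratio exponentially small in $\zeta^{-3}$. They left arbitrary masses and eccentricities open. Guardia, Paradela and Seara [GPS] allowed any $m_0\ne m_1$, for small $\zeta$ and $C\le G\le\zeta^{-1/3}$. Unbounded growth for $m_0\neq m_1$ and all $\zeta$ was announced in the talk abstract [P]. The subsequent paper [GPS] has the restrictions just stated, and I know of no proof of the announced result. Oscillatory motions for all masses and small $\zeta$ were constructed in [GMSS].

*The full problem.* Moeckel [M] built chaotic motions near triple collision, at small angular momentum. At large angular momentum and for $m_0\ne m_1$, Guardia, Martín, Paradela and Seara [GMPS] built oscillatory motions with a nearly circular binary. Guardia and Paradela [GP] obtained orbits that visit a locally dense set of inner ellipses. Capiński and Gidea [CG] gave a computer-assisted proof of diffusion for the Neptune–Triton masses and a very small third mass. Clarke, Féjoz and Guardia [CFG] obtained large drifts with four bodies in space.

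Theorem A gives drift across the whole range of eccentricities, with three bodies and no condition on the masses. Theorem B removes all restrictions on the masses, the eccentricity and the size of the drift.

### Method

As in [DKRS], the third body moves on nearly parabolic orbits. Each passage near the binary changes two adiabatic invariants by exponentially small amounts. We must show that these two changes can be controlled independently.

We do not compute the changes on real orbits. We compute them where the angle between the pericenters has imaginary part about $-\log G$, and we find that their amplitude has zeros there. A zero rules out a linear relation between the two changes. The three circles theorem carries this fact back to the real domain. Orbits are then constructed by nested intervals, in the manner of Sitnikov and Alekseev [S, Al].

## 2. Coordinates and basic estimates

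### 2.1 Equations and conventions

Normalize $m_0+m_1=1$. Let $w\in\mathbb C$ be the vector from body 0 to body 1. Let $(1+m_2)^{1/3}q$ be the vector from their center of mass to body 2. Put $r=|q|$ and
$$(\rho_0,\rho_1)=\frac{(-m_1,m_0)}{(1+m_2)^{1/3}},\qquad \kappa=\frac{m_2}{m_0m_1(1+m_2)^{1/3}},\qquad\sigma=m_0\rho_0^2+m_1\rho_1^2 .$$
The equations are $\ddot w=-w/|w|^3+\kappa\nabla_wV$ and $\ddot q=-q/r^3+\nabla_qV$, where
$$V=\frac1r\Big[\sum_{j=0,1}m_j\Big(1-\frac{\rho_jw}{q}\Big)^{-1/2}\Big(1-\frac{\rho_j\bar w}{\bar q}\Big)^{-1/2}-1\Big]
=\frac\sigma r\Big(\frac{3w^2}{8q^2}+\frac{w\bar w}{4q\bar q}+\frac{3\bar w^2}{8\bar q^2}\Big)+\cdots.\tag{1}$$

Let $(u,h,\alpha,G)$ be the canonical Kepler elements of $q$: time since pericenter, energy, argument of pericenter and angular momentum. For $h=0$,
$$q=\tfrac12e^{i\alpha}(G+is)^2,\qquad r=\tfrac12(G^2+s^2),\qquad u=\tfrac12G^2s+\tfrac16s^3.\tag{2}$$
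Let $\Gamma$ be the angular momentum of $w$. We treat two cases together.

* **Full problem, $\kappa>0$.** After scaling and reflection, the integrals are
$$\tfrac12|\dot w|^2-|w|^{-1}+\kappa(h-V)=-\tfrac12,\qquad\Gamma+\kappa G=\kappa\Theta,$$
with $\Theta$ large. Put $y=\Gamma$. Fix a small $\delta_0>0$, and let $Y$ be a small complex neighborhood of $[-1+\delta_0,1-\delta_0]$.
* **Restricted problem, $\kappa=0$.** Here $\Gamma=\pm\sqrt{1-\zeta^2}$ is constant and $\Theta$ is a large auxiliary parameter. Put $y=1-G/\Theta$. Let $Y$ be a small complex disc about $0$, on which $|G^3/\Theta^3-1|<10^{-3}$.

Constants are independent of $\Theta$, and $o(1)$ refers to $\Theta\to\infty$. The symbol $O^*$ allows an extra power of $\Theta$. Complex domains are shrunk slightly, finitely many times, without comment. Put
$$\nu=\Theta^3,\qquad\varepsilon=e^{-\nu/3},\qquad\varrho=\varepsilon^{4/5}.$$
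Choose $U,U_0\in2\pi\mathbb N$ with $U\sim\varepsilon^{-9/8}$ and $U_0\sim\nu\log\Theta$.

### 2.2 The eccentric anomaly as time

We use Levi-Civita action-angle variables, as in Féjoz [F]. Let $a=(1+2\kappa h)^{-1}$. Write $w=Z^2$ and $\dot w=p/(2\bar Z)$, with
$$Z=a^{1/4}\Big(\sqrt{\tfrac{L+\Gamma}2}\,e^{i(g+\ell)/2}-\sqrt{\tfrac{L-\Gamma}2}\,e^{i(g-\ell)/2}\Big),\qquad p=4a^{-1/2}\partial_\ell Z .$$
Then
$$w=\sqrt a\,e^{ig}\big(L\cos\ell-\sqrt{L^2-\Gamma^2}+i\Gamma\sin\ell\big),\qquad|w|=\sqrt a\,\big(L-\sqrt{L^2-\Gamma^2}\cos\ell\big).\tag{3}$$
The energy relation becomes $L=\sqrt a\,(1+\kappa|w|V)$. Up to an exact form, the Liouville form is
$$\kappa^{-1}(L\,d\ell+\Gamma\,dg)-\big(u+a\sqrt{L^2-\Gamma^2}\sin\ell\big)dh+G\,d\alpha .$$

Reduce by rotations: set $g=0$ and measure $\alpha$ from the inner pericenter. Define $k,K,v$ by
$$\sqrt a=1-\kappa k,\qquad L=1-\kappa K,\qquad u=a^{3/2}v-a\sqrt{L^2-\Gamma^2}\sin\ell.\tag{4}$$
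Since $dk=a^{3/2}dh$, the form becomes $k\,dv+G\,d\alpha-K\,d\ell$, up to a closed form. Thus, with $\ell$ as time, $(v,k)$ and $x=(\alpha,G)$ evolve under the Hamiltonian
$$K=k+\mathcal V(v,k,x,\ell),\qquad\mathcal V=-\sqrt a\,|w|\,V .$$
Here $L$ is determined implicitly by the energy relation. The function $\mathcal V$ is $2\pi$-periodic in $\ell$ and $\alpha$, and it is regular at collisions of the binary.

For $\kappa=0$ the same holds with $a=L=1$ and $k=h$. This is just the substitution $t=\ell-\zeta\sin\ell$. From now on a prime denotes $d/d\ell$, unless another variable is indicated.

### 2.3 Complex orbits

On complex orbits $q$ and $\bar q$ are independent, and $r,|w|,\bar w$ denote analytic continuations. The time $\ell$ is always real.

The parabola (2) has a complex collision at $u=iG^3/3$. We use elements based at this collision. With $\mathsf c=\cosh(s\sqrt{h/2})$ and $\mathsf s=\sinh(s\sqrt{h/2})/\sqrt{h/2}$, put
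$$q=-\tfrac12e^{i\hat\alpha}\mathsf s^2,\quad\bar q=-\tfrac12e^{-i\hat\alpha}(\mathsf s+2iG\mathsf c)^2,\quad r=\tfrac12\mathsf s(\mathsf s+2iG\mathsf c),\quad\hat u=\int_0^sr\,ds.\tag{5}$$
These are Kepler motions with energy $h$ and angular momentum $G$. On $s=0$ the Liouville form is $G\,d\hat\alpha+2i\,dG$, so the elements $(\hat u,h,\hat\alpha,G)$ are canonical.

Define $\hat v$ from $\hat u$ by (4), and put $\hat x=(\hat\alpha,G)$. For $|k|\le c\Theta^{-2}$, scaling gives
$$\hat v=v-iG^3/3+O(\Theta^5k),\qquad\hat\alpha=\alpha+O(\Theta^2k).\tag{6}$$
This change commutes with translations of $v$ and $\alpha$.

Let $\mathbb H=\{\operatorname{Im}\tau>-1.99\,\Theta\}$. For $\tau\in\mathbb H\setminus\{0\}$ put
$$\hat v_0=\tau^2(\tau+3i\Theta)/6,\qquad d=|\hat v_0|,\qquad \lambda=1+|\tau|^2.$$
The strip $-0.665\nu<\operatorname{Im}\hat v_0<0$ lifts to $\mathbb H$. We use the lift that contains the real parabola $\operatorname{Im}\tau=-\Theta$, and its continuations.

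Suppose $|\hat u-\hat v_0|\le cd$, $|h\tau^2|\le c$ and $y\in Y$. Divide the last equation of (5) by $\hat v_0$ and regard it as an equation for $s/\tau$. It is a small perturbation of an equation with the uniformly simple root $1$. Hence $s$ is holomorphic in all the data, and
$$|r|\asymp|\tau|(\Theta+|\tau|),\qquad|q|\asymp|e^{i\hat\alpha}||\tau|^2,\qquad|\bar q|\asymp|e^{-i\hat\alpha}|(\Theta+|\tau|)^2.\tag{7}$$

Let $\mu$ denote the size of $|r|^{-1}(|q|^{-2}+|\bar q|^{-2})$ given by (7). Suppose $d,|q|,|\bar q|$ exceed a large constant. Then $L$ is found by contraction, and $\mathcal V=O(\mu)$ on the polydisc $|\hat v-\hat v_0|\le cd$, $|k|\le c/\lambda$. Cauchy estimates give
$$|k'|\le C\mu/d,\qquad|\hat x'|\le C\mu,\qquad|\hat v'-1|\le C\mu\lambda.\tag{8}$$
For $d\ge c\nu$ the same holds in the variables $(v,k,x)$, by (6).

Put $z=Ge^{-i\alpha}$. By (7),
$$\begin{aligned}
&\mu\le Ce^{2|\operatorname{Im}\alpha|}d^{-2},&&\lambda\asymp d^{2/3}&&(d\ge c\nu),\\
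&\mu\le C(\Theta d)^{-1/2}(|z|^2d^{-2}+\Theta^{-2}),\quad&&\lambda\asymp1+d/\Theta\quad&&(d\le\nu,\ |z|\ge1).
\end{aligned}$$
Integrating along horizontal lines $\hat v_0=\ell+\mathrm{const}$ gives the following bounds, up to constants. Here $C_1$ is a large constant.

| | Region | $\int\mu/d$ | $\int\mu$ | $\int\mu\lambda$ |
|---|---|---|---|---|
| (a) | $\lvert\operatorname{Im}\alpha\rvert\le\frac65\log\Theta,\ d\ge c\nu$ | $\Theta^{-18/5}$ | $\Theta^{-3/5}$ | $\Theta^{7/5}$ |
| (b) | $1\le\lvert z\rvert\le10\Theta,\ d\ge c\Theta^{10/7}$ | $\Theta^{-29/14}$ | $\Theta^{-9/14}$ | $\Theta$ |
| (c) | $\lvert z\rvert\asymp1,\ d\ge c\Theta^{5/4}$ | $\Theta^{-3}$ | $\Theta^{-1}$ | $\Theta$ |
| (d) | $\lvert z\rvert\asymp1,\ C_1\le d\le C\Theta^{5/4}$ | $\Theta^{-1/2}$ | $\Theta^{-1/2}$ | $\Theta^{-1/2}$ |

By (8), the three columns bound the changes of $k$, $\hat x$ and $\hat v-\ell$. In each row the second entry is $o(1)$ and the third is $o(\min d)$. So an orbit stays in the polydiscs, and obeys these bounds, as long as $|k|\lambda=o(1)$.

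This last condition holds for an orbit that starts at $d\asymp U$ with $|k|\le\varrho$. While $d$ decreases, it holds because $|k|\le\varrho+C\mu$. Afterwards the first column gives it for $d\le2U_0$ in (a)–(c), and throughout (d).

### 2.4 Two tools

**Lemma 1.** *Let $f$ be holomorphic on a rectangle with sides parallel to the axes, of lengths between $40$ and $H$. Suppose $|f(\phi+2\pi)-f(\phi)|\le\eta$ wherever both terms are defined. Then, at distance at least $10$ from the boundary, $f$ differs by $O(H\eta)$ from a $2\pi$-periodic holomorphic function.*

*Proof.* Apply Cauchy's formula with kernel $\frac12\cot\frac{\phi_1-\phi}2$ on a subrectangle of width $2\pi$. The horizontal sides contribute a periodic function. The vertical sides cancel up to $O(H\eta)$ at points at distance at least $1$ from them. Translating the subrectangle horizontally changes the periodic function by $O(H\eta)$. ∎

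We may therefore shift contours in the Fourier coefficients of $f$, at the cost of this error.

**Lemma 2** (Neishtadt [N]). *Let $H(X,t)$ be periodic and continuous in $t$, with mean $\langle H\rangle$. Suppose it is holomorphic in the canonical variables $X$ on the complex $c_0$-neighborhood of a set, and that $|H-\langle H\rangle|+|\nabla\langle H\rangle|\le\eta$ there, with $\eta$ small. Then on the $c_0/2$-neighborhood there is a periodic exact symplectic change of variables that transforms $H$ into*
$$H_*(X)+O(e^{-c/\eta}),\qquad H_*=\langle H\rangle+O(\eta^2).$$
*The change is $O(\eta)$-close to the identity and equals the identity at $t=0$. Constants depend only on $c_0$, the period and the dimension. Reality, periodicity in angles and holomorphic dependence on parameters are preserved.*

We recall the proof. Each step removes the oscillating part $R$ by the time-one flow of $\int_0^tR$. The first step leaves a remainder $O(\eta^2)$. Each later step halves the remainder and loses $C\eta$ of the neighborhood. One takes $c/\eta$ steps.

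## 3. The return map

### 3.1 One passage

In this subsection $|k|\le\varrho$, $|\operatorname{Im}\alpha|\le\frac65\log\Theta$ and $y\in Y$. The *phase* is $\phi=v-\ell$. In the variables $(\phi,k,x)$ the Hamiltonian is $\mathcal V$.

**An intermediate chart.** Apply Lemma 2 to $K$ on $|v-U_0|\le cU_0$, $|k|\le cU_0^{-2/3}$. Use the variables $(v/U_0,\,U_0k,\,x)$ and $\eta=C/U_0$. The remainder is $O(\varepsilon^{10})$.

Take flow-box coordinates for $H_*$ based on $v=U_0$. On $|v-U_0|\le10\nu$ we obtain exact symplectic coordinates
$$\tilde\phi=\phi+O(\Theta^{12/5}),\qquad\tilde k=H_*=k+O(\Theta^{-3}),\qquad\tilde x=x+O(\Theta^{-3/5}).\tag{9}$$
They are constant along orbits up to $O(\varepsilon^9)$.

Start at time $\pm U$ with data $(\phi,k,x)$, flow to time $U_0$, and read off the coordinates (9). Call the resulting map $\Pi^\pm$. By (a):

* $\Pi^+$ is defined for $|\operatorname{Re}\phi|,|\operatorname{Im}\phi|\le4\nu$;
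* $\Pi^-$ is defined for $|\operatorname{Re}\phi|\le\nu$, $|\operatorname{Im}\phi|\le0.33\nu$.

Both differ from the identity by errors of the sizes in (9).

Shifting $\phi$ by $2\pi$ amounts to shifting the initial and final times by $2\pi$. By (8), shifting the initial time changes $(\phi,k/\varrho,x)$ by $O^*(U^{-4/3})=O^*(\varepsilon^{3/2})$. By Cauchy estimates, $\Pi^\pm-\mathrm{id}$ is therefore periodic in $\phi$ up to $O^*(\varepsilon^{3/2})$.

Lemma 1 now shows that $\Pi^+-\mathrm{id}$ is independent of $\phi$ up to $O^*(\varepsilon^{3/2})$ on $|\phi|\le2\nu$. Likewise $\Pi^--\mathrm{id}$ is independent of $\phi$ up to $O^*(\varepsilon^{0.99}e^{|\operatorname{Im}\phi|})$.

To identify the constant value of $\tilde k$, consider the loop on which $v=\pm U$, $k$ and $x$ are fixed and $\ell$ decreases by $2\pi$. Its Poincaré–Cartan integral is $2\pi k+O^*(U^{-2})$. Transport it by the flow to the chart. There the form is $\tilde k\,d\tilde\phi+\tilde G\,d\tilde\alpha$, up to exact and negligible terms, and $\tilde k,\tilde x$ are almost constant on the loop. Hence
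$$\tilde k\circ\Pi^+=k+O^*(\varepsilon^{3/2}),\qquad\tilde k\circ\Pi^-=k+O^*(\varepsilon^{0.99}e^{|\operatorname{Im}\phi|}).\tag{10}$$

Thus $\Pi^+$ is $o(1)$-close to the identity in the variables $(\phi/\nu,k/\varrho,x)$. So is $\Pi^-$ on $|\operatorname{Im}\phi|\le\nu/20$, where the last error is $O^*(\varepsilon^{0.84})=o(\varrho)$. On this strip the flow map from time $-U$ to time $U$ is therefore defined:
$$(\Pi^+)^{-1}\Pi^-:\ (\phi,k,x)\mapsto(\phi^+,k^+,x^+).$$

**The generating function.** Regard
$$S=k^+(\phi^+-\phi)+G^+(\alpha^+-\alpha)-\int(k\,d\phi+G\,d\alpha-\mathcal V\,d\ell)\tag{11}$$
as a function of $(\phi,k^+,\alpha,G^+)$. Then
$$k=k^++S_\phi,\qquad G=G^++S_\alpha,\qquad\phi^+=\phi+S_{k^+},\qquad\alpha^+=\alpha+S_{G^+}.$$
The function $S$ is periodic in $\alpha$. Its derivatives with respect to the two end times are $\pm\mathcal V=O(\varepsilon^2)$, so it is periodic in $\phi$ up to $O(\varepsilon^2)$. Also $S_\phi=O^*(\varepsilon^{0.84})$ on the strip. By Lemma 1, for bounded $\phi$,
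$$S=S_0+S_1e^{-i\phi}+S_{-1}e^{i\phi}+O^*(\varepsilon^{1.14}),\qquad S_{\pm1}=O^*(\varepsilon^{0.99}),$$
where the $S_j$ are Fourier coefficients over $[0,2\pi]$.

Let $W(k,\alpha,G^+)$ be the first-order Taylor polynomial of $S_0$ at $k^+=0$. Then $W_k=O(\Theta^{12/5})$. Let $P_k$ be the exact symplectic map of the variable $x$ generated by $W(k,\cdot)$.

For $|k^+|\le\varepsilon^{0.98}$ we may replace $S_0$ by $W$, and $S_{\pm1}$ by their values at $k^+=0$. By Cauchy estimates on $|k^+|\le\varrho$, the error is $O^*(\varepsilon^{1.16})$. Define
$$A(x)=\frac1{2\pi}\int_0^{2\pi}\tilde k\circ\Pi^-(\phi,0,x)\,e^{i\phi}\,d\phi=O^*(\varepsilon^{0.99}).$$
By (10), $A$ equals $iS_1$, expressed in the initial variables, up to $O(\varepsilon^{1.1})$. Linearizing in $S_{\pm1}$, we find for real data with $|k|\le\varepsilon^{0.99}$:
$$k^+=k-f_\phi+O(\varepsilon^{1.1}),\qquad x^+=P_{k^+}\big(x+(f_G,-f_\alpha)\big)+O(\varepsilon^{1.1}),\tag{12}$$
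where $f=2\operatorname{Re}(-iA(x)e^{-i\phi})$.

### 3.2 The amplitude and its complex zeros

Put $\zeta=\sqrt{1-\Gamma^2}$, $t=\ell-\zeta\sin\ell$ and $w=\cos\ell-\zeta+i\Gamma\sin\ell$. Define the entire function
$$F_\Gamma(z)=\sum_{j=0,1}m_j\int_{\ell=0}^{2\pi}e^{\rho_jzw-it}\,dt .$$

**Lemma 3.** *For real $\Gamma\in(-1,1)$, the function $F_\Gamma$ has infinitely many zeros.*

*Proof.* Choose $\beta$ with $\cosh\beta=1/\zeta$ and $\sinh\beta=\Gamma/\zeta$. On the contour $\ell=s+i\beta$ we have $w=\zeta(\cos s-1)$. Hence
$$\int e^{zw-it}dt=i\int_{-\pi}^{\pi}e^{z\zeta(\cos s-1)}\,d\big(e^{-it(s+i\beta)}\big).$$
This is the Laplace transform of an integrable function on $[-2\zeta,0]$. That function vanishes only if $e^{-it(s+i\beta)}$ is even in $s$. This is impossible, because this loop has winding number $-1$.

Since $\rho_0<0<\rho_1$, the two terms of $F_\Gamma$ come from functions supported on opposite sides of $0$. So $F_\Gamma$ is a nonzero function of exponential type. By the Riemann–Lebesgue lemma it tends to $0$ as $z\to\pm i\infty$. With finitely many zeros it would be a polynomial times an exponential, and such a function cannot tend to $0$ in both directions. ∎

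**Lemma 4.** *Let $y\in Y$.*

1. *For $1\le|z|\le10\Theta$ we have $|e^{G^3/3}A|\le\exp(2\Theta^{10/7})$.*
2. *For $z$ in any fixed compact subset of $\{|z|>1\}$, there is a holomorphic function $\psi(x)=O(\Theta)$ such that*
$$A=-i(2\pi G)^{-1/2}\,e^{-G^3/3+i\psi}\,\big(F_\Gamma(z)+o(1)\big).$$

*Proof.* Write $\hat\phi=\phi-iG^3/3$.

(1) By (b), for $\operatorname{Im}\hat\phi\le-\Theta^{10/7}$ the orbit reaches time $U_0$ with $k=O(\Theta^{-29/14})=o(U_0^{-2/3})$. So it enters the chart, and $\Pi^-$ extends up to this height. It remains periodic up to $O^*(\varepsilon^{3/2})$, by the same argument as before. Shift the contour in the definition of $A$, using Lemma 1.

(2) Take $b\in2\pi\mathbb N$ with $b\sim\Theta^{5/4}$, and let $|\hat\phi|\le b/2$. By (c), at time $-b$ the orbit has
$$k=O(\Theta^{-3}),\qquad\hat x=x+O(\Theta^{-1}),\qquad\hat v-\ell=\hat\phi+O(\Theta).$$
By Rouché's theorem the last quantity vanishes at a unique point $\hat\phi=\psi(x)=O(\Theta)$. Put $\varphi=\hat\phi-\psi$. By Cauchy estimates, $\hat v-\ell=\varphi(1+O(\Theta^{-1/4}))$ at time $-b$, for $|\varphi|\le b/4$.

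Consider the rectangle $|\operatorname{Re}\varphi|\le30$, $-b/5\le\operatorname{Im}\varphi\le-2C_1$. By (d) the orbit continues to time $b$. Let $\mathsf k(\varphi)=O(\Theta^{-1/2})$ be the value of $k$ at that time. Near the bottom of the rectangle, $\mathsf k=O(\Theta^{-3})$ by (c). Shifting $\varphi$ by $2\pi$ changes $\mathsf k$ by $O(\Theta^{-3}/b)$, by (8) at $d\asymp b$.

So $\mathsf k$ is within $O(\Theta^{-3})$ of a periodic function. Estimate the modes $e^{-in\varphi}$ with $n\ge1$ at the top, and all other modes at the bottom. This gives
$$\mathsf k(\varphi)=c_1e^{-i\varphi}+O(\Theta^{-1/2}e^{2\operatorname{Im}\varphi})+O(\Theta^{-3}),\qquad c_1=O(\Theta^{-1/2}).\tag{13}$$

We compute $c_1$ at a bounded height. For bounded $\hat u$, (5) gives
$$q\sim i\hat u/z,\qquad r\sim(2G)^{1/2}(i\hat u)^{1/2},\qquad\bar q\to\infty .$$
Along the orbit, $\hat u=t+\varphi+o(1)$ at bounded times. We integrate $k'=-\partial_{\hat v}\mathcal V$. Since $\Theta^{1/2}|k'|\le Cd^{-3/2}$, dominated convergence gives
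$$(2G)^{1/2}\,\mathsf k(\varphi)=\int_{-\infty}^\infty\partial_\varphi\Big[\sum_jm_j\big(i(t+\varphi)-\rho_jzw\big)^{-1/2}-\big(i(t+\varphi)\big)^{-1/2}\Big]dt+o(1).$$
On a horizontal line below the branch point, $\int e^{iu}(iu-\beta)^{-1/2}du=2\sqrt\pi\,e^{\beta}$. Therefore
$$c_1=-i(2\pi G)^{-1/2}(F_\Gamma(z)+o(1)).$$

For $\operatorname{Im}\varphi\le-2\log\Theta+O(1)$, (13) gives $\mathsf k=O(\Theta^{-5/2})=o(U_0^{-2/3})$. By (c) the orbit then continues into the chart, and $\tilde k=\mathsf k+O(\Theta^{-3})$. Shift the contour defining $A$ to the height $\operatorname{Im}\varphi=-2\log\Theta$, where $|e^{i\varphi}|=\Theta^2$. We obtain
$$A=e^{-G^3/3+i\psi}\big(c_1+O(\Theta^{-1})\big)+O^*(\varepsilon^{3/2}),$$
which proves the claim. ∎

### 3.3 The secular motion

Put $j(y)=(\Theta/G)^3(5-3\Gamma^2)$.

**Lemma 5.** *For $y\in Y$,*
$$-\frac{4\nu}{\pi\sigma}W(0,\alpha,G)-j(y)=\begin{cases}O(\Theta^{-2}),&|\operatorname{Im}\alpha|\le2,\\O(\Theta^{-1/20}),&|\operatorname{Im}\alpha|\le1.15\log\Theta.\end{cases}$$

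*Proof.* For bounded $\operatorname{Im}\alpha$ we have $\mu=O(d^{-2})$. During the passage, $k$, $x$ and $\phi$ then change by $O(\Theta^{-6})$, $O(\Theta^{-3})$ and $O(\Theta^{-1})$. By (11), $S=-\int V\,dt+O(\Theta^{-6})$, where the integral is taken along the unperturbed motion.

Average over the phase. By (2), $\int r^{-3}du=2\pi/G^3$ and $\int r^{-1}q^{-2}du=0$. The time average of $|w|^2$ is $(5-3\Gamma^2)/2$. The terms omitted in (1) contribute $O(\Theta^{-5})$. This proves the first estimate.

For the second it suffices to prove
$$G^+-G=O(\Theta^{-3})\qquad\text{for }\phi=k=0,\quad-\tfrac65\log\Theta\le\operatorname{Im}\alpha\le0.\tag{14}$$
Indeed, by reality this gives $W_\alpha(0,\cdot)=O(\Theta^{-3})$ on the whole strip of half-width $\frac65\log\Theta$. The nonconstant Fourier modes are then $O(\Theta^{-3-1/20})$ on the smaller strip.

The bound (14) is better than row (a) because of a cancellation. We compare the system with a model in which the passage has no net effect.

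*Reduction to the model.* Take $\mu=\Theta^{12/5}d^{-2}$. Times $|\ell|\ge\Theta^6$ contribute $O(\Theta^{-18/5})$ to (14). For $|\ell|\le\Theta^6$, integrating (8) from the nearer end gives $|k|\le C\mu=o(1/d)$.

Let $\mathcal V_0$ be obtained from $\mathcal V$ by setting $a=L=1$, $h=k$, $\hat u=\hat v$, and dropping the factor $(1-\rho_jw/q)^{-1/2}$ in (1). Work on the smaller polydiscs with $|k|\le1/d$. Since $|q|\ge c|\bar q|$,
$$\mathcal V-\mathcal V_0=O(|r|^{-3}+\mu/d)=O(d^{-2}).$$
Make one averaging step, with generator $\int(\mathcal V_0-\langle\mathcal V_0\rangle)d\ell=O(\mu)$. It adds an error $O(\mu/d+\mu^2)=O(d^{-2})$. The Hamiltonian becomes $k+\langle\mathcal V_0\rangle+O(d^{-2})$.

The quantity $k+\langle\mathcal V_0\rangle$ now has derivative $O(d^{-3})$, so it is $O(\nu^{-2})$ throughout. Let $k_0(\hat v,\hat x)$ be the small solution of $k+\langle\mathcal V_0\rangle=0$, and put
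$$X_0=\frac{(\partial_G,-\partial_{\hat\alpha})\langle\mathcal V_0\rangle}{1+\partial_k\langle\mathcal V_0\rangle}\bigg|_{k=k_0}.$$
The orbit satisfies
$$d\hat x/d\hat v=X_0+O(d^{-2}+\mu d\,\nu^{-2}).$$
The error has integral $O(\Theta^{-3})$, and the Lipschitz constant of $X_0$ has integral $o(1)$. By Gronwall's inequality it suffices to prove (14) for the model $d\hat x/d\hat v=X_0$.

*The model.* Write $\hat v=\tau^2(\tau+3i\Theta)/6$. The definition of $\mathcal V_0$ requires only that $|\bar q|$ be large. So, by (7), $\mathcal V_0$ is holomorphic for all $\tau\in\mathbb H\setminus\{0\}$ and $|k|\le c|\tau|^{-2}$, with bound
$$C\Theta^{12/5}|\tau|^{-1}(\Theta+|\tau|)^{-5}=o(|\tau|^{-2}).$$
Hence $k_0$ and $X_0$ are holomorphic on $\mathbb H\setminus\{0\}$, and
$$\frac{d\hat x}{d\tau}=\tfrac12\tau(\tau+2i\Theta)X_0=O\big(\Theta^{12/5}(\Theta+|\tau|)^{-4}\big).$$
The singularity at $\tau=0$ is removable. Solutions therefore exist and are single-valued on the half-plane $\mathbb H$. The two ends of our path have $|\tau|\asymp\Theta^2$. Joining them by a large arc in $\mathbb H$ shows that the total change of $\hat x$ is $O(\Theta^{-18/5})$. ∎

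For $|k|\le\Theta^{-6}$ we now have $W=O(\Theta^{-3})$ on $|\operatorname{Im}\alpha|\le1.15\log\Theta$. Let $\beta(t)$ increase smoothly from $0$ to $1$, with flat ends. The isotopy generated by $\beta(t)W$ exhibits $P_k$ as the period map of a Hamiltonian $\dot\beta(t)\,(W+O(\Theta^{-6}))$.

Apply Lemma 2 in the variables $(\alpha/\log\Theta,\,G)$, with $\eta=C/(\nu\log\Theta)$. It shows that $P_k$ agrees up to $O(\varepsilon^2)$ with the time-one map of a Hamiltonian $\mathcal H(k,x)=W+O(\Theta^{-6})$. Put
$$J=-\frac{4\nu}{\pi\sigma}\mathcal H .$$
This function is bounded and holomorphic for $|k|\le\Theta^{-6}$, $|\operatorname{Im}\alpha|\le1.1\log\Theta$ and $y\in Y$. It is real on real points. On this domain $J(0,x)-j(y)$ satisfies both estimates of Lemma 5.

Let $\Phi$ be the time-one map of $\mathcal H(0,\cdot)$. Define, at $k=0$,
$$B=J_kA+i(J_GA_\alpha-J_\alpha A_G).\tag{15}$$

### 3.4 From one passage to the next

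Let $\Sigma$ be the real section $v=-U$. Its coordinates are $(\theta,k,x)$, where $\theta\in\mathbb R$ is the value of $\ell$. For $k<0$ put
$$T(k)=2\pi a^{-3/2}(-2h)^{-3/2},\qquad\text{so that}\quad dT/dk\asymp|k|^{-5/2}.$$

**Proposition 6.** *Consider an orbit through $(\theta_n,k_n,x_n)\in\Sigma$ with $|k_n|\le\varepsilon^{0.99}$. It returns to $\Sigma$ if $k^+<-\varepsilon^2$, and it escapes if $k^+>\varepsilon^2$. If it returns, then $(k_{n+1},x_{n+1})=(k^+,x^+)+O(\varepsilon^{9/8})$, and*
$$\begin{aligned}
k_{n+1}&=k_n+2\operatorname{Re}\big(A(x_n)e^{i\theta_n}\big)+O(\varepsilon^{1.1}),\\
J(k_{n+1},x_{n+1})&=J(k_n,x_n)+2\operatorname{Re}\big(B(x_n)e^{i\theta_n}\big)+O(\varepsilon^{1.1}),\\
x_{n+1}&=\Phi(x_n)+O(\varepsilon^{0.97}),\\
\theta_{n+1}&=\theta_n+T\big(k_{n+1}+O(\varepsilon^2)\big)+O(1).
\end{aligned}$$
*The returning orbits form an open set. The return data are continuous on it, and $\theta_{n+1}\to\infty$ as one approaches an escaping orbit.*

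*Proof.* For the passage use (12), with $\phi\equiv-\theta_n$ up to a negligible error, and the near invariance of $J$ under $P_k$.

After the passage, $r\asymp R:=U^{2/3}$. While $r\ge R/10$, we have $\ddot r=-(1+o(1))r^{-2}$ in physical time. So $r$ either increases to infinity or has a single maximum. In both cases
$$\int r^{-p}dt=O(R^{3/2-p})\qquad(p>3/2).$$
By (3) the same bound holds for $\int r^{-p}d\ell$. Since $\nabla_qV=O(r^{-4})$, the energy $h$ changes by $O(R^{-3})=O(\varepsilon^{9/4})$. Likewise $G$ changes by $O(R^{-3/2})=O(\varepsilon^{9/8})$. This gives the criterion for return.

On a returning orbit $|h|r=O(1)$. Measure $u$ from the nearest pericenter. Differentiating Kepler's equation gives $|\partial_hq|\le Cr^2$ and $|\partial_Gq|+|u\,\partial_uq|\le Cr$. Hence $v'=1+O(r^{-2})$ and $\alpha'=O(r^{-3})$. At the apocenter the reference pericenter changes, and $v$ drops by $T(k)$. The formulas follow. The last assertion follows from continuous dependence on initial data. ∎

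## 4. Independence of the two changes

Call a real level curve $\gamma$ of $J(0,\cdot)$ *admissible* if it is a graph over the $\alpha$-circle contained in

* $|G-\Theta|\le3$, when $\kappa=0$;
* $-1+\delta_0\le y\le0$ or $\delta_0\le y\le1-\delta_0$, when $\kappa>0$.

For $\kappa=0$ we have $J_y\asymp1$. For $\kappa>0$,
$$J_y=-6y+\frac{15}{\kappa\Theta}+O(|y|\Theta^{-1}+\Theta^{-2}),$$
so $|J_y|\asymp|y|+\Theta^{-1}$ in the stated regions. In both cases $J_\alpha=O(\Theta^{-2})$. The following facts result.

* Admissible curves fill these regions, except within $O(1/\Theta)$ of the boundaries.
* Each extends holomorphically to $|\operatorname{Im}\alpha|\le c$, and $G$ varies by $O(1/\Theta)$ on the extension.
* Along each, $\Phi$ moves $\alpha$ in a fixed direction, by an amount between $c\Theta^{-4}$ and $C\Theta^{-3}$.

Fix a value $G_0$ of $G$ on $\gamma$. Put
$$M=e^{-G_0^3/3}=\varepsilon e^{O(\Theta^2)},\qquad D=\Theta^{13/9}.$$
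We will use that $\Theta^{10/7}\log\Theta=o(D)$ and $D^2=o(\nu)$.

**Proposition 7.** *For large $\Theta$, every admissible $\gamma$ and every real unit vector $\xi$,*
$$\max_\gamma|\xi_1A+\xi_2B|\ge Me^{-D}.$$

*Proof.* Suppose this fails along a sequence $\Theta\to\infty$, and write $f=\xi_1A+\xi_2B$. Pass to a subsequence on which $y\to y_*$ and $\Gamma\to\Gamma_*$ uniformly on $\gamma$.

*The complex curve.* For $|\operatorname{Im}\alpha|\le1.1\log\Theta$, solve the equation of $\gamma$ for $y$ near $y_*$. By Lemma 5 and Rouché's theorem there is exactly one root, unless $\kappa>0$ and $y_*=0$. In that case there are two roots $y_\pm$. All roots tend uniformly to $y_*$.

In the two-root case, $\Delta=(y_+-y_-)^2$ is holomorphic, periodic and bounded, and $|J_y|^2\asymp|\Delta|$ at the roots. Thus $|\Delta|\ge c\Theta^{-2}$ on the real circle.

The mean of $\log|\Delta|$ over a horizontal circle is convex in $\operatorname{Im}\alpha$. It is bounded above, and it is at least $-C\log\Theta$ at height $0$. So it is at least $-C\log\Theta$ everywhere, and its slope is bounded on $|\operatorname{Im}\alpha|\le1.05\log\Theta$. By Jensen's formula, $\Delta$ has a bounded number of zeros there.

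By Lemma 3, after passing to a further subsequence, we can choose a zero $z_0$ of $F_{\Gamma_*}$ with $|z_0|>10$ and a closed disc $\Omega$ of small fixed radius about $\alpha=i\log(z_0/\Theta)$ on which $\Delta\neq0$. The roots are holomorphic on $\Omega$. The mean value property of $\log|\Delta|$ gives $|J_G|\ge\Theta^{-C}$ on the half-size disc. In the one-root case any zero with $|z_0|>10$ will do, and this bound is immediate.

*A lower bound on each branch.* Along a branch, (15) reads $B=J_kA+iJ_G\,dA/d\alpha$. Take a small concentric circle in $\Omega$ on which the limit function $F_{\Gamma_*}$ has no zero. By Lemma 4, on this circle $|e^{G^3/3}A|\ge e^{-C\Theta}$ and $|B/A|\le\Theta^C$. By Hurwitz's theorem $A$ has $m\ge1$ zeros inside. Therefore
$$\oint\frac{f}{J_GA}\,d\alpha=-2\pi m\,\xi_2 .$$
Hence $|\xi_2|\le\Theta^C\max|f/A|$. Since $\xi_1=f/A-\xi_2B/A$, a bound of the same form holds for $\xi_1$. As $|\xi|=1$, we conclude that $|e^{G^3/3}f|\ge e^{-C\Theta}$ at some point of the circle.

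By Lemma 4, $|e^{G^3/3}f|\le\exp(3\Theta^{10/7})$ for $2\le|z|\le5\Theta$. Poisson's inequality then shows that, on each branch, the mean of $\log|e^{G^3/3}f|$ over $\partial\Omega$ is at least $-C\Theta^{10/7}$.

*The contradiction.* The product of $e^{G^3/3}f$ over the branches is a single-valued holomorphic function on the annulus $1-\log\Theta\le\operatorname{Im}\alpha\le0$. It is at most $\exp(6\Theta^{10/7})$ there. By assumption it is at most $e^{-D/2}$ on the real circle. By the three circles theorem its logarithm is at most $-cD/\log\Theta$ on $\partial\Omega$. This contradicts the lower bound. ∎

Fix $x_0\in\gamma$. Put
$$x_n^0=\Phi^n(x_0),\qquad A_n=A(x_n^0),\qquad B_n=B(x_n^0),\qquad\Xi=\lceil\exp\Theta^{5/2}\rceil .$$
Then $\Xi=\varepsilon^{-o(1)}$ and $|A_n|+|B_n|\le\varepsilon e^{C\Theta^2}$.

A *revolution* is the block of indices for which the lifted angle of $x^0_n$ lies in a half-open interval of length $2\pi$. It has between $c\Theta^3$ and $C\Theta^4$ indices. Call $n$ *good* if $|A_n|\ge\varepsilon^{1.01}$, and *bad* otherwise.

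**Lemma 8.** *In every revolution the following holds.*

1. *All but $CD$ indices satisfy $|A_n|\ge\varepsilon e^{-C\Theta^2}$. We call these indices strong.*
2. *For either sign there are unit complex numbers $\omega_n$, indexed by the good $n$, such that*
$$\sum_{\rm good}\operatorname{Re}(A_n\omega_n)=0,\qquad\pm\sum_{\rm good}\operatorname{Re}(B_n\omega_n)-\sum_{\rm bad}|B_n|\ge\varepsilon/\Xi .$$

*Proof.* Regard $A$ and $B$ as functions of $\alpha$ on the extension of $\gamma$. By Lemma 4 they are bounded by $Me^D$ for $|\operatorname{Im}\alpha|\le c$.

(1) By Proposition 7, $|A|\ge Me^{-D}$ at some real point. Cover the real circle by a fixed family of small discs. The three circles theorem, applied along a chain of discs, gives a point with $|A|\ge Me^{-CD}$ in each of them. By Jensen's formula $A$ has at most $CD$ zeros near the real circle.

Divide out these zeros and apply Harnack's inequality. This gives $|A|\ge Me^{-CD\log\Theta}$ at real points whose distance from the zeros is at least $\Theta^{-5}$. The points $x_n^0$ are $c\Theta^{-4}$ apart, so at most $CD$ indices are excluded.

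(2) For $\beta\in\mathbb R$ put $f=\pm B+\beta A$, and let $\|f\|$ be its maximum modulus on $\gamma$. By Proposition 7, $\|f\|\ge\sqrt{1+\beta^2}\,Me^{-D}$. The three lines theorem gives $|f|\le C\|f\|$ on $|\operatorname{Im}\alpha|\le c/D$. Hence $|df/d\alpha|\le CD\|f\|$ on the real circle.

It follows that at least $c\nu/D$ indices have $|f(x^0_n)|\ge\|f\|/2$. At a bad index, $|B_n|\le\|f\|+|\beta|\varepsilon^{1.01}\le2\|f\|$. Since $D=o(\nu/D)$,
$$\sum_{\rm good}|\pm B_n+\beta A_n|-\sum_{\rm bad}|B_n|\ge\|f\|\ge\varepsilon/\Xi .$$

By convex duality, the infimum over $\beta$ of the first sum equals the maximum of $\pm\sum\operatorname{Re}(B_n\omega_n)$ subject to $|\omega_n|\le1$ and $\sum\operatorname{Re}(A_n\omega_n)=0$. Take a maximizer. Move each $\omega_n$ along the chord $\operatorname{Re}(A_n\omega_n)=\mathrm{const}$ to the unit circle, in a direction that does not decrease the objective. ∎

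## 5. Construction of the orbits

An *arc* is a continuous family of orbits parametrized by a compact interval. A *launch arc at $x_0$* is an arc crossing $\Sigma$ such that

* $|k|+|x-x_0|\le\varepsilon^{1.08}$ on the arc;
* $\theta$ covers an interval of length $2\pi$;
* $|A(x_0)|\ge\varepsilon/\Xi$.

By Lemma 8, every admissible curve has a point with a launch arc: take $k=0$, $x=x_0$ and $\theta\in[0,2\pi]$.

**Proposition 9.** *Let a launch arc at a point $x_0$ of an admissible curve be given, and choose a sign. There are $N\le\Xi^6$ and a subarc whose $N$-th return is a launch arc at a point $x_*$ with*
$$\varepsilon\le\pm\big(J(0,x_*)-J(0,x_0)\big)\le\varepsilon^{0.9}.$$
*On this subarc $|x_n-x^0_n|\le\varepsilon^{0.9}$ for $n\le N$. The last excursion can be made as long as we please.*

*Proof.* **Step 1: a plan.** We assign a unit number $\omega_n$ to each good index. These numbers define a nominal energy. Put $k^0_0=0$. At good indices put $k^0_{n+1}=k^0_n+2\operatorname{Re}(A_n\omega_n)$, and at bad indices make no change. The plan has three stages.

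* At $n=0$ and at the following strong indices, lower $k^0$ by $\varepsilon/\Xi$, until it equals $-\varepsilon\Xi$.
* Use the numbers given by Lemma 8 during $\Xi^5$ revolutions.
* At strong indices raise $k^0$ by $\varepsilon/\Xi$, until it equals $-\varepsilon/\Xi$. Then wait for two consecutive strong indices, and call them $N-1$ and $N$.

At all other good indices $n<N-1$, choose $\operatorname{Re}(A_n\omega_n)=0$. The first and third stages take $O(\Xi^2)$ steps, and $N\le\Xi^6$. Moreover
$$-2\varepsilon\Xi\le k^0_n\le-\varepsilon/\Xi\qquad(1\le n\le N-1).$$

Suppose an orbit of the arc satisfies
$$|e^{i\theta_n}-\omega_n|\le\varepsilon^{0.01}\tag{16}$$
at the good indices up to some step. We apply Proposition 6 inductively.

Action-angle coordinates of $\mathcal H(0,\cdot)$ near $\gamma$ have derivatives bounded by powers of $\Theta$. So
$$|x_n-x^0_n|=O^*\big((n+1)^2\varepsilon^{0.97}\big)\le\varepsilon^{0.9}.$$
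We may therefore replace $A(x_n),B(x_n)$ by $A_n,B_n$ in Proposition 6. Summing gives $k_n=k^0_n+O(\varepsilon^{1.005})$. In particular the orbit keeps returning.

Suppose now that (16) holds at all good $n<N-1$. The second stage increases $\pm J$ by at least $\varepsilon\Xi^4$, whatever the phases at the bad indices. The remaining steps, including step $N-1$, change $J$ by at most $\varepsilon\Xi^3$. The total gain lies between $2\varepsilon$ and $\varepsilon^{0.95}$.

**Step 2: realizing the phases.** Between two consecutive good indices there are $O(D)$ bad ones. For each such run, possibly empty, choose $\eta\in[\varepsilon^{1.05},\varepsilon^{1.04}]$ so that no $|A_n|$ of the run lies in $[\eta\Theta^{-5},\eta]$. This is possible because $D\log\Theta=o(\nu)$. Call an index *active* if it is good or if $|A_n|>\eta$.

Assign a window of phases, modulo $2\pi$, to each active index. For good $n<N-1$ it is the interval of radius $\varepsilon^{0.01}$ about $\arg\omega_n$. For the other active indices, including $N-1$, it is a full turn.

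We claim that for each active $m\le N-1$ there is a subarc, inside the previous ones, on which $\theta_m$ ranges exactly over its window and $k_m$ varies by at most $3\eta/\Theta$. At a good $m>0$, the value $\eta$ here is that of the preceding run. The claim holds for $m=0$ by the definition of a launch arc.

Assume it for $m$, and let $n$ be the next active index. We first show that $k_{m+1}$ varies by at least $\eta$ on the subarc. If $m$ is good, $2\operatorname{Re}(A_me^{i\theta_m})$ varies by at least $c\varepsilon^{1.03}$. If $m$ is bad, it varies by at least $4\eta$. In both cases this dominates the variation of $k_m$ and the error term.

Choose a further subarc on which $k_{m+1}$ ranges exactly over an interval of length $\eta/\Theta$, with the minimum at one endpoint $s_0$ and the maximum at the other endpoint $s_1$. The inactive steps between $m$ and $n$ change $k$ by at most $\eta\Theta^{-2}$ in total. So for $m<l\le n$, the energy $k_l$ varies by at most $3\eta/\Theta$, and
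$$k_l(s_1)-k_l(s_0)\ge\eta/(2\Theta).$$
Since $dT/dk\ge c\varepsilon^{-2.47}$, Proposition 6 gives
$$\theta_l(s_1)-\theta_l(s_0)\ge\varepsilon^{-1.4}\qquad(m<l\le n).\tag{17}$$
By continuity there is a subarc on which $\theta_n$ ranges exactly over its window. This proves the claim.

**Step 3: a new launch arc.** At index $N-1$ we have $k_{N-1}=-\varepsilon/\Xi+O(\varepsilon^{1.005})$. The phase makes a full turn, and $|A_{N-1}|$ is much larger than $\varepsilon/\Xi$. So some orbits of the subarc return and some escape.

Let $s_*$ be an escaping endpoint of an interval of returning orbits, and let $x_*$ be its value of $x^+$. Then $k^+(s_*)=O(\varepsilon^2)$. As $s\to s_*$ within that interval, $\theta_N\to\infty$, while $(k_N,x_N)$ stays within $O(\varepsilon^{1.1})$ of $(0,x_*)$. Since $N$ is strong, $|A(x_*)|\ge\varepsilon e^{-C\Theta^2}$. Compact subintervals arbitrarily close to $s_*$ therefore give the required launch arcs. ∎

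Proposition 9 can be iterated indefinitely, with arbitrary signs, as long as the curves remain admissible. Finitely many iterations cross any compact interval of admissible levels. The nested compact subarcs have a common point. Its orbit exists for all positive time, and we can make its excursions unbounded.

### Proof of Theorem A

On the orbits just constructed, $r\ge c\Theta^2$ and $h-V=O(\Theta^{-6})$. The binary therefore has semimajor axis $1+O(\Theta^{-6})$, and $\zeta^2=1-\Gamma^2+O(\Theta^{-6})$. This gives the last assertion of the theorem.

**(1)** Take $\delta_0$ small compared with $\delta^2$. Work in $\delta_0\le\Gamma\le1-\delta_0$ or in $-1+\delta_0\le\Gamma\le-\delta_0$, according to the chosen orientation. Iterate Proposition 9 so as to visit, in order, admissible curves on which $|\sqrt{1-\Gamma^2}-\zeta_i|<\delta/2$. Since $\Gamma$ stays away from $0$, there is no collision. At every passage $r$ returns to size $O(\Theta^2)$, so the orbit is oscillatory.

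**(2)** Start near $\Gamma=-1+\delta_0$. Increase $J$ until the maximum of $\Gamma$ on the current curve lies in $[-2\Theta^{-5},-\Theta^{-5}]$. Then run the construction of Proposition 9 once more. The flow of $\mathcal H$ changes $\Gamma$ at rate $O(\Theta^{-5})$. Hence some index $1\le l\le N-1$ has
$$-\Theta^{-4}\le\Gamma(x^0_l)\le-\Theta^{-5}.$$

During this passage $\dot\Gamma=-\kappa\,\partial_\alpha V$. The time average of $w^2$ is $\frac52\zeta^2$. Use (1) and (2), and integrate the oscillating part by parts once. At the point $s$ of the parabola we obtain
$$\Gamma=\Gamma(x_l)-5\kappa\sigma\zeta^2\operatorname{Re}\big(e^{-2i\alpha}(G+is)^{-3}\big)+O(\Theta^{-5}).$$
On $|s|\le2G$ the argument of $(G+is)^{-3}$ varies by more than $2\pi$. So, whatever $\alpha$ is, $\Gamma\ge c\Theta^{-3}$ during a time interval of length at least $c\nu$. During the preceding excursion, which lasts at least $\varepsilon^{-1.4}$, we have $\Gamma<0$.

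By (17) there is a subarc on which $\theta_l$ ranges exactly over an interval $[\theta,\theta+3U]$. Its earliest orbit has $\Gamma>0$ at some time $\ell_*\in2\pi\mathbb Z\cap[\theta,\theta+2U]$. At that time its latest orbit is still on the preceding excursion, so it has $\Gamma<0$. By continuity some orbit has $\Gamma=0$ at time $\ell_*$. By (3), $w=0$ at that time. This orbit, stopped at its first collision, is the required solution. ∎

### Proof of Theorem B

For a given large $\Theta$, Proposition 9 lets us move freely in $|G-\Theta|\le2$. It remains to check that $\Theta$ can be replaced by $\Theta\pm1$ between two iterations.

This replacement changes $\varepsilon$ by a factor $e^{O(\Theta^2)}$. Take the last excursion long enough to cross both the old and the new section. Between the two sections, $k$ changes by $O(\varepsilon^2)$ and $x$ by $O(\varepsilon^{1.1})$.

For either value of $\Theta$, the number $4|A(x_*)|$ is, up to $O(\varepsilon^{1.09})$, the oscillation over all phases of the energy change in one passage. So the two values of $|A(x_*)|$ agree to that order. Step 3 gives the bounds $|k|+|x-x_*|=O(\varepsilon^{1.1})$ and $|A(x_*)|\ge\varepsilon e^{-C\Theta^2}$, which are stronger than a launch arc requires. We therefore obtain a launch arc for the new $\Theta$.

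Thus we can steer $G$ up and down throughout a half-line. Within one application of Proposition 9, $G$ varies by $O(1/\Theta)$. Steer across $[G_i-\frac14,G_i+\frac14]$ for $i=1,2,\ldots$ in turn, and let the excursions become unbounded. The intermediate value theorem gives the times $t_i$. Sequences $G_i\to\infty$ give $G(t)\to\infty$, and bounded sequences give oscillatory solutions. ∎

## References

[A] V. I. Arnold, *Instability of dynamical systems with several degrees of freedom*, Soviet Math. Dokl. 5 (1964).

[Al] V. M. Alekseev, *Quasirandom dynamical systems I–III*, Math. USSR Sbornik (1968–69).

[CFG] A. Clarke, J. Féjoz, M. Guardia, *Why are inner planets not inclined?*, arXiv:2210.11311.

[CG] M. Capiński, M. Gidea, *Arnold diffusion in the full three-body problem*, arXiv:2504.09273.

[DKRS] A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, *Global instability in the restricted planar elliptic three body problem*, Comm. Math. Phys. 366 (2019), 1173–1228.

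[F] J. Féjoz, *Averaging the planar three-body problem in the neighborhood of double inner collisions*, J. Differential Equations 175 (2001).

[GMPS] M. Guardia, P. Martín, J. Paradela, T. M. Seara, *Hyperbolic dynamics and oscillatory motions in the 3 body problem*, arXiv:2207.14351.

[GMSS] M. Guardia, P. Martín, L. Sabbagh, T. M. Seara, *Oscillatory orbits in the restricted elliptic planar three body problem*, arXiv:1506.04551.

[GP] M. Guardia, J. Paradela, *Partially hyperbolic dynamics in the 3-body problem*, arXiv:2512.02133.

[GPS] M. Guardia, J. Paradela, T. M. Seara, *A degenerate Arnold diffusion mechanism in the restricted 3-body problem*, arXiv:2302.06973.

[M] R. Moeckel, *Symbolic dynamics in the planar three-body problem*, Regul. Chaotic Dyn. 12 (2007).

[N] A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

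[P] J. Paradela, *Arnold diffusion in the restricted planar elliptic three body problem*, talk abstract, JISD, Centre de Recerca Matemàtica, 2022.

[S] K. Sitnikov, *The existence of oscillatory motions in the three-body problem*, Soviet Physics Dokl. 5 (1960).
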